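\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{rema}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Linearization of commuting circle diffeomorphisms]{A short proof of smooth linearization for commuting circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fayad and Khanin proved that commuting smooth circle diffeomorphisms whose rotation numbers are simultaneously Diophantine can be smoothly linearized. We give a short proof that starts from Denjoy's theorem and uses no other result of linearization theory. The $C^\infty$ theorem of Herman and Yoccoz is included as the case of one map.
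\end{abstract}

\section{Introduction}

In this paper we reprove the global linearization theorem for commuting circle diffeomorphisms (Theorem \ref{main} below). The proof rests on one construction: an explicit measure that all the maps preserve up to a very small error.

We first recall the background. By Denjoy's theorem \cite{D}, an orientation preserving $C^2$ diffeomorphism of the circle with irrational rotation number $\theta$ is conjugate to the rotation $R_\theta:x\mapsto x+\theta$ by an orientation preserving homeomorphism. The regularity of this homeomorphism is a problem of small divisors. Arnol'd \cite{A} solved it for analytic maps close to a Diophantine rotation. The closeness assumption was removed by Herman \cite{H} for almost every $\theta$, and by Yoccoz \cite{Y} for every Diophantine $\theta$. Other approaches to a single map, with sharp results in finite differentiability, are developed in \cite{KS,KO,KT}. See \cite{EFK} for a survey.

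Moser \cite{M} considered several commuting maps. He proved a local theorem under the simultaneous condition \eqref{dioph} below, and showed that this condition can hold while every irrational rotation number in the group is Liouville. His question about the global statement was answered by Fayad and Khanin \cite{FK}. They enlarge the family of maps in order to produce overlapping strings of well-behaved continued fraction denominators. Along these strings they propagate a recurrence inequality of Yoccoz, which gives a $C^1$ conjugacy. Higher regularity then comes from the convexity and bootstrap estimates of \cite[Section 8]{Y}. To our knowledge this has remained the only proof. Petkovi\'c \cite{P} recently treated $C^3$ pairs by renormalization, and obtained a $C^1$ conjugacy for almost every rotation vector.

The present proof needs no strings, no auxiliary generators, no intermediate $C^1$ theorem, no convexity inequalities and no KAM scheme. The estimates on derivatives that it uses are proved in full. Smoothness is read directly from the Fourier coefficients of the inverse conjugacy.

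Several ingredients are borrowed. Lemma \ref{schwarz} is a uniform version of Yoccoz's Schwarzian estimate. Working near a point of least displacement, and transporting the result by the dynamics, is also his idea. Lemma \ref{twoscales} is a rough substitute for his recurrence inequality, and we use it in the same spirit as \cite{Y,FK}. Multiplying denominators of different angles, as in Lemma \ref{arith}, is done in \cite{FK}. The field \eqref{defX} is the interpolating vector field that Gelfreich and Vieiro \cite{GV,GV2} introduced for averaging near-identity maps. Lemma \ref{equi} is a standard equidistribution estimate. What we believe to be new is the use of this field to build an almost invariant measure for the whole group (Proposition \ref{measure}), and the two deductions made from it in Sections \ref{secholder} and \ref{secsmooth}.

\section{Results}

Let $\T=\R/\Z$, and let ${\rm Diff}^\infty_+(\T)$ be its group of orientation preserving $C^\infty$ diffeomorphisms. Write $\|\cdot\|$ for the distance to $\Z$. The numbers $\theta_1,\ldots,\theta_d$ are \emph{simultaneously Diophantine} if there are $c,\nu>0$ such that
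\begin{equation}\label{dioph}
\max_{1\le i\le d}\|k\theta_i\|\ge c|k|^{-\nu}\qquad\text{for all }k\in\Z\setminus\{0\}.
\end{equation}

\begin{theo}[Fayad--Khanin]\label{main}
Let $d\ge1$, and let $f_1,\ldots,f_d\in{\rm Diff}^\infty_+(\T)$ commute pairwise. If their rotation numbers $\theta_1,\ldots,\theta_d$ satisfy \eqref{dioph}, then there is $h\in{\rm Diff}^\infty_+(\T)$ such that $h\circ f_i\circ h^{-1}=R_{\theta_i}$ for all $i$.
\end{theo}

\begin{rema}
Some of the $\theta_i$ may be rational or Liouville. For $d=1$ the statement is the $C^\infty$ theorem of Herman and Yoccoz. The optimality of \eqref{dioph}, and the deduction of the analytic case from Theorem \ref{main} and \cite{M}, are discussed in \cite{FK}. We make no attempt to economize on derivatives.
\end{rema}

\section{Plan of the proof of Theorem \ref{main}}

By \eqref{dioph}, some $\theta_i$ is irrational. Let $h$ be the Denjoy conjugacy of the corresponding $f_i$, and put $H=h^{-1}$. Each $h\circ f_j\circ H$ commutes with an irrational rotation, so it is a rotation, necessarily $R_{\theta_j}$. We must show that $H$ is a smooth diffeomorphism.

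We lift all maps to $\R$ without changing their names, and set
\[
\phi_s=H\circ R_s\circ h\quad(s\in\R),\qquad M(t)=\max_x\,(\phi_t(x)-x)\quad(t>0).
\]
Thus $(\phi_s)$ is a continuous flow, and $f_i=\phi_{\theta_i}$ for suitable real representatives $\theta_i$. The function $M$ is the modulus of continuity of $H$. It is nondecreasing and tends to $0$ with $t$.

If the flow were smooth, its generator would be a vector field invariant under every $f_i$. As a substitute, we differentiate the flow numerically, with step $t$ and to order $K$. When $t$ is a closest return distance of one of the angles, this gives a positive field $X$, and the measure $dx/X$ is preserved by \emph{all} the $f_i$ up to a relative error $O(M(t)^{K/4})$. This is proved in Section \ref{secmeasure} and requires no Diophantine condition. Section \ref{secarith} shows that \eqref{dioph} supplies enough such steps $t$.

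The measure is then used twice. In Section \ref{secholder}, a count of disjoint intervals gives $M(\eps^B)\le\max(\eps^{1/2},M(\eps)^B)$ for a fixed $B$, so that $H$ is H\"older. The error $M(t)^{K/4}$ is then an arbitrarily large power of $t$. In Section \ref{secsmooth}, it follows that $h$ carries $dx/X$ very close to a multiple $L\,ds$ of Lebesgue measure. In other words, $dH$ is very close to $L\,(X\circ H)\,ds$. But $X\circ H$ is a linear combination of translates of $H$, so this is a linear relation for $H$. It forces the Fourier coefficients of $H-\id$ to decay rapidly.

Constants, written $C$ or $O(\cdot)$, may depend on the maps $f_i$, on $K$ and on the order of a derivative. They never depend on $t$, on the number of iterations or on the point.

\section{Preliminary: scales}\label{secarith}

Let $\theta$ be irrational, with convergents $p_n/q_n$ ($n\ge1$), and put $t_n=|q_n\theta-p_n|=\|q_n\theta\|$. The sequence $t_n$ decreases to $0$, and classically
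\begin{equation}\label{cf}
\tfrac12\le q_{n+1}t_n\le1,\qquad \|j\theta\|\ge t_n\quad\text{for }0<j<q_{n+1}.
\end{equation}
For $0\le j<q_{n+1}$, the point $j\theta$ is within $t_n$ of $jp_{n+1}/q_{n+1}$. The latter points cut $\T$ into arcs of length $1/q_{n+1}\le2t_n$. Hence
\begin{equation}\label{dense}
\text{every closed arc of length $4t_n$ contains some $j\theta$ with $0\le j<q_{n+1}$.}
\end{equation}

\begin{defin}
The numbers $t_n$ are the \emph{scales} of $\theta$. A rational number has no scales.
\end{defin}

If $t_n$ is a scale of $\theta_i$, then $\phi_{t_n}$ equals $f_i^{\pm q_n}$ up to an integer translation. In particular it is smooth.

\begin{Lemma}\label{arith}
There is $B>1$ such that, for every small $\eps>0$, one of the $\theta_i$ has two scales $t,t'$ with
\[
t\le\eps\qquad\text{and}\qquad\eps^B\le t'\le t^2 .
\]
\end{Lemma}

\begin{proof}
Put $A=d(\nu+1)+1$. We first show that, for small $\eps$, the interval $[\eps^A,\eps]$ contains a scale of some $\theta_i$. If $\theta_i$ is rational, let $k_i$ be its denominator. Otherwise let $k_i=q_n$, where $t_n$ is the largest scale of $\theta_i$ not exceeding $\eps$; then $k_i\le1/t_{n-1}$ and $t_{n-1}>\eps$. In both cases $k_i\le1/\eps$. Condition \eqref{dioph} for $k=k_1\cdots k_d\le\eps^{-d}$ gives
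\[
c\,\eps^{d\nu}\le\max_i\|k\theta_i\|\le\eps^{-d}\max_i\|k_i\theta_i\|.
\]
So some $\|k_i\theta_i\|$ is at least $\eps^A$, and it is the required scale.

Now apply this to $\eps_a=\eps^{(2A)^a}$ for $a=0,\ldots,d$. Two of the $d+1$ scales obtained belong to the same angle. Since $\eps_{a+1}=(\eps_a^A)^2$, they satisfy the lemma with $B=A(2A)^d$.
\end{proof}

\section{Almost invariant measures}\label{secmeasure}

\subsection{Derivatives of a composition}

\begin{Lemma}\label{schwarz}
Let $\gamma_0=\id$ and $\gamma_{j+1}=\varphi_j\circ\gamma_j$ for $0\le j<N$, where each $\varphi_j$ is one of $f_1^{\pm1},\ldots,f_d^{\pm1}$. Suppose that $\Lambda>0$ satisfies $\sum_{j<N}(D\gamma_j)^2\le\Lambda^2$ everywhere. Then
\begin{equation}\label{tame0}
|D^k\gamma_j|\le C_k\Lambda^{k-1}D\gamma_j\qquad(k\ge1,\ 0\le j\le N),
\end{equation}
where $C_k$ depends only on $k$ and on $f_1,\ldots,f_d$.
\end{Lemma}

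\begin{proof}
Let $b_j=D^2\gamma_j/D\gamma_j$, a periodic function. The Schwarzian derivative of $\gamma_j$ is $S\gamma_j=Db_j-\frac12b_j^2$, and its chain rule gives
\begin{equation}\label{riccati}
Db_j=\tfrac12b_j^2+\sum_{l<j}(S\varphi_l\circ\gamma_l)\,(D\gamma_l)^2 .
\end{equation}
We prove by induction on $r$ that $|D^rb_j|\le C\Lambda^{r+1}$ for all $j$. At a maximum of $|b_j|$ we have $Db_j=0$, so \eqref{riccati} gives the case $r=0$.

Assume the bound up to order $r$. Differentiating $D^2\gamma_j=b_jD\gamma_j$ repeatedly gives \eqref{tame0} for $k\le r+2$. For $l<N$ we also have $D\gamma_l\le\Lambda$. Hence, for $a\le r$,
\[
|D^a(S\varphi_l\circ\gamma_l)|\le C\Lambda^a,\qquad \big|D^a\big((D\gamma_l)^2\big)\big|\le C\Lambda^a(D\gamma_l)^2 .
\]
Differentiating \eqref{riccati} $r$ times, we get
\[
|D^{r+1}b_j|\le C\Lambda^{r+2}+C\Lambda^r\sum_{l<j}(D\gamma_l)^2\le C\Lambda^{r+2}.
\]
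This completes the induction, and \eqref{tame0} has been obtained along the way.
\end{proof}

\subsection{The interpolating vector field}

Fix an integer $K\ge1$. By Lagrange interpolation there are real numbers $c_0,\ldots,c_K$ such that $\sum_jc_jP(j)=DP(0)$ for every polynomial $P$ of degree at most $K$. In particular $\sum c_j=0$ and $\sum jc_j=1$. By Taylor's formula, every smooth function $F$ satisfies
\begin{equation}\label{numdiff}
\Big|\sum_{j=0}^Kc_jF(j)-DF(0)\Big|\le C\max_{[0,K]}|D^{K+1}F| .
\end{equation}
Given a scale $t$, define
\begin{equation}\label{defX}
X(x)=\sum_{j=0}^Kc_j\,\phi_{jt}(x).
\end{equation}
Since $\sum c_j=0$, the function $X$ is $1$-periodic and $|X|\le C$.

\begin{prop}\label{measure}
Let $t=t_n$ be a scale of $\theta_i$, small enough in terms of $K$ and the maps. Then $X>0$, and the measure $\omega=dx/X(x)$ has the following properties, with $\delta=CM(t)^{K/4}<1$.
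\begin{itemize}
\item[(a)] For every $x$, we have $\omega([x,\phi_t(x)])\le C$.
\item[(b)] If $\gamma$ is one of $f_1,\ldots,f_d$, or if $\gamma=f_i^j$ with $|j|\le q_{n+1}$, then
\[
e^{-\delta}\omega(E)\le\omega(\gamma E)\le e^{\delta}\omega(E)\qquad\text{for every Borel set }E.
\]
\end{itemize}
\end{prop}

\begin{proof}
Put
\[
g=\phi_t,\qquad q=q_{n+1},\qquad m=\min(g-\id)>0,\qquad\eta=M(t)^{1/4}.
\]
We may take $\eta$ as small as we please. Choose $f=f_i^{\pm1}$ so that $g$ is $f^{q_n}$ up to an integer translation, and note that \eqref{cf} and \eqref{dense} hold for both $\pm\theta_i$. Let
\[
\Gamma=\{f^j:0\le j\le2q\}\cup\{f_l\circ f^j:1\le l\le d,\ 0\le j<q\}.
\]

\medskip
\noindent\emph{Step 1: derivatives.} Let $I=[x,g(x)]$. By \eqref{cf}, any $q$ consecutive intervals $f^j(I)$ have disjoint interiors in $\T$, so $\sum_{j<2q}|f^j(I)|\le2$. As $\ln Df$ is Lipschitz, $\ln Df^j$ varies by at most $C$ on $I$ for $0\le j\le 2q$. Hence $Df^j(x)\le C|f^j(I)|/m$. Since $|f^j(I)|\le M(t)=\eta^4$, we obtain
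\[
\sum_{j<2q}Df^j(x)^2\le C\eta^4/m^2 .
\]
Lemma \ref{schwarz} now gives
\begin{equation}\label{tame}
|D^k\gamma|\le C_k(\eta^2/m)^{k-1}D\gamma\qquad(\gamma\in\Gamma,\ k\ge1).
\end{equation}
Choose $x_0$ with $g(x_0)-x_0=m$, so that $Dg(x_0)=1$. Let $U$ be the interval $|x-x_0|\le m/\eta$. By \eqref{tame} with $k=2$, each $\ln D\gamma$, $\gamma\in\Gamma$, varies by $O(\eta)$ on $U$. All this applies to $g$, and in particular $Dg=1+O(\eta)$ on $U$.

\medskip
\noindent\emph{Step 2: interpolation of the orbits near $x_0$.} The coordinate $z=\eta(x-x_0)/m$ identifies $U$ with $[-1,1]$. In this coordinate $g$ becomes
\[
G(z)=z+\eta v(z),\qquad\text{where }v(z)=(g(x)-x)/m .
\]
We have $v(0)=1$ and $Dv(0)=0$. For $k\ge2$, \eqref{tame} gives
\[
D^kv=m^{k-1}\eta^{-k}D^kg=O(\eta^{k-2})\qquad\text{on }[-1,1].
\]
So $v$ and each of its derivatives are $O(1)$ on $[-1,1]$. It follows that the interval
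\[
J=[x_0,g^5(x_0)]
\]
has length $O(m)$, and that $z=O(\eta)$ and $v=1+O(\eta)$ on $J$.

Define $w_1=v$ and
\[
w_{k+1}(z)=\frac{w_k(G(z))-w_k(z)}{\eta}=v(z)\int_0^1Dw_k\big(z+\sigma\eta v(z)\big)\,d\sigma .
\]
By induction on $k\le K$, the function $w_k$ and each of its derivatives are $O(1)$ on $[-2^{-k},2^{-k}]$.

Let $y\in J$ have coordinate $z$. The $k$-th forward difference of the sequence $(g^j(y))_{j\ge0}$ at $j=0$ is $m\eta^{k-1}w_k(z)$. By Newton's formula, the polynomial
\[
P(\tau)=y+m\sum_{k=1}^K\binom{\tau}{k}\eta^{k-1}w_k(z)
\]
satisfies $P(j)=g^j(y)$ for $0\le j\le K$. On $[0,K]$ we have
\begin{equation}\label{poly}
DP=m(1+O(\eta)),\qquad D^kP=O(m\eta^{k-1})\quad(k\ge1).
\end{equation}
In particular $P([0,K])\subset U$, and $X(y)=\sum c_jP(j)=DP(0)=m(1+O(\eta))$.

\medskip
\noindent\emph{Step 3: almost invariance on $J$.} Let $\gamma\in\Gamma$, and keep $y$ and $P$ as above. The derivative $D^{K+1}(\gamma\circ P)$ is a sum of a bounded number of terms
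\[
(D^a\gamma\circ P)\,D^{k_1}P\cdots D^{k_a}P,\qquad a\ge1,\quad k_1,\ldots,k_a\ge1,\quad k_1+\cdots+k_a=K+1 .
\]
By Step 1 and \eqref{poly}, each term is bounded on $[0,K]$ by
\[
C\,D\gamma(y)\,(\eta^2/m)^{a-1}\,m^a\eta^{K+1-a}\le C\,D\gamma(y)\,m\,\eta^K .
\]
Because $\gamma$ commutes with $g$, we have $g^j(\gamma(y))=\gamma(P(j))$. So \eqref{numdiff} gives
\[
X(\gamma(y))=\sum_{j=0}^Kc_j\,\gamma(P(j))=D\gamma(y)\,DP(0)+O\big(D\gamma(y)\,m\,\eta^K\big),
\]
that is,
\begin{equation}\label{invariance}
X(\gamma(y))=D\gamma(y)\,X(y)\,\big(1+O(\eta^K)\big)\qquad(y\in J,\ \gamma\in\Gamma).
\end{equation}

\medskip
\noindent\emph{Step 4: the whole circle.} The interval $h(J)$ has length $5t$. By \eqref{dense}, every interval $[x,g(x)]$ is therefore contained, modulo $1$, in some $f^a(J)$ with $0\le a<q$. By \eqref{invariance}, $X$ is positive on $f^a(J)$ and $\omega(f^a(J))\le2\omega(J)\le C|J|/m\le C$. This proves that $X>0$, and also (a).

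Property (b) passes to inverses, so we may assume that $\gamma=f_l$, or that $\gamma=f^j$ with $0\le j\le q$. Write any $x$ as $f^a(y)$ modulo $1$, with $y\in J$ and $0\le a<q$. Both $\gamma\circ f^a$ and $f^a$ belong to $\Gamma$. Dividing the two corresponding relations \eqref{invariance} gives
\[
X(\gamma(x))=D\gamma(x)\,X(x)\,\big(1+O(\eta^K)\big),
\]
and (b) follows by a change of variables.
\end{proof}

\section{Proof of H\"older continuity}\label{secholder}

\begin{Lemma}\label{twoscales}
Fix $K$. If $t'<t$ are sufficiently small scales of the same $\theta_i$, then
\[
M(t')\le C\big(t'/t+M(t)^{K/8}\big).
\]
\end{Lemma}

\begin{proof}
Write $t=t_n$ and $t'=t_l$. Let $\omega$ and $\delta$ be given by Proposition \ref{measure} at the scale $t$, and put $\lambda=\sqrt\delta<1$. We show that $M(t')\le C(t'/t+\lambda)$.

Suppose first that $t_{l-1}\ge\lambda t$. By \eqref{cf}, $q_l\le1/(\lambda t)\le2q_{n+1}/\lambda$. Up to an integer translation, $\phi_{t'}$ is thus a composition of at most $3/\lambda$ maps as in (b). So it changes $\omega$-measures by a factor between $e^{-3\lambda}$ and $e^{3\lambda}$. Fix $x$, and set
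\[
I=[x,\phi_{t'}(x)],\qquad N=\lfloor\min(t/t',1/\lambda)\rfloor\ge1 .
\]
The intervals $\phi_{t'}^a(I)$, $0\le a<N$, have disjoint interiors and lie in $[x,\phi_t(x)]$. Each has measure at least $e^{-3}\omega(I)$. By (a) and the bound $X\le C$,
\[
|I|\le C\omega(I)\le C/N\le C(t'/t+\lambda),
\]
as required.

If $t_{l-1}<\lambda t$, let $l'$ be the first index with $t_{l'}<\lambda t$. Then $n<l'<l$, and the first case applies to $t_{l'}$. Hence $M(t')\le M(t_{l'})\le C\lambda$.
\end{proof}

\begin{prop}\label{holder}
There is $\alpha\in(0,1)$ such that $M(\eps)\le\eps^\alpha$ for all small $\eps$.
\end{prop}

\begin{proof}
Take $K\ge8(B+1)$. Applying Lemma \ref{twoscales} to the scales of Lemma \ref{arith} gives
\[
M(\eps^B)\le M(t')\le C\big(\eps+M(\eps)^{B+1}\big).
\]
Since $M(\eps)\to0$, there is $\eps_0\in(0,1)$ such that $M(\eps_0)<1$ and
\[
M(\eps^B)\le\max\big(\eps^{1/2},M(\eps)^B\big)\qquad(0<\eps\le\eps_0).
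\]
Choose $0<u\le1/(2B)$ with $M(\eps_0)\le\eps_0^u$. By induction, $M(\eps)\le\eps^u$ for $\eps=\eps_0,\eps_0^B,\eps_0^{B^2},\ldots$ As $M$ is nondecreasing, $M(\eps)\le\eps^{u/B}$ for all $\eps\le\eps_0$.
\end{proof}

\section{Higher regularity}\label{secsmooth}

We fix $\alpha$ as in Proposition \ref{holder} and put $\kappa=\alpha/(\nu+2)$. We write $\chi_k(s)=e^{-2\pi\mathrm{i}ks}$, and $|\Phi|_\alpha$ for the sum of the supremum norm and the $\alpha$-H\"older constant of a function $\Phi$ on $\T$.

\subsection{Almost invariance implies equidistribution}

\begin{Lemma}\label{equi}
Let $0<\delta<1$. Let $\rho$ be a probability measure on $\T$ such that $e^{-\delta}\rho(E)\le\rho(E+\theta_i)\le e^\delta\rho(E)$ for all $i$ and all Borel sets $E$. Then every $\alpha$-H\"older function $\Phi$ satisfies
\[
\Big|\int_\T\Phi\,d\rho-\int_\T\Phi\,ds\Big|\le C|\Phi|_\alpha\,\delta^\kappa .
\]
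\end{Lemma}

\begin{proof}
Let $\hat\rho(k)=\int\chi_k\,d\rho$. The hypothesis gives $|\chi_k(\theta_i)-1|\,|\hat\rho(k)|\le e^\delta-1\le2\delta$ for each $i$. By \eqref{dioph}, $|\hat\rho(k)|\le C\delta|k|^\nu$ for $k\ne0$.

The $N$-th Fej\'er kernel is at most $\min(N,1/(Ns^2))$ for $|s|\le\frac12$. So the $N$-th Fej\'er mean of $\Phi$ is uniformly within $C|\Phi|_\alpha N^{-\alpha}$ of $\Phi$. It is a trigonometric polynomial of degree less than $N$, it has the same average as $\Phi$, and its coefficients are bounded by $|\Phi|_\alpha$. The difference of the two integrals is therefore at most $C|\Phi|_\alpha(N^{-\alpha}+\delta N^{\nu+1})$. Take $N=\lceil\delta^{-1/(\nu+2)}\rceil$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

The periodic function $\psi=H-\id$ is $\alpha$-H\"older by Proposition \ref{holder}. We estimate its Fourier coefficients $\hat\psi(k)=\int\chi_k\psi\,ds$. Since $\psi$ is real, it suffices to consider $k>0$.

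Fix any $K$, and let $k$ be large. Lemma \ref{arith} with $\eps=k^{-1/(2B)}$ provides a scale $t$ with
\[
k^{-1/2}\le t\le k^{-1/(2B)}.
\]
Let $X$, $\omega$, $\delta$ be as in Proposition \ref{measure}, and let $L=\omega([0,1])$. The circle is covered by $\lceil1/t\rceil$ intervals of the form $[x,\phi_t(x)]$. So (a) and Proposition \ref{holder} give
\begin{equation}\label{Ldelta}
L\le Ck^{1/2},\qquad\delta\le Ck^{-\alpha K/(8B)} .
\end{equation}
By (b), the probability measure $\rho=L^{-1}h_*\omega$ on $\T$ satisfies the hypothesis of Lemma \ref{equi}. We apply that lemma to
\[
\Phi(s)=\chi_k(s)\,X(H(s))=\chi_k(s)\Big(t+\sum_{j=0}^Kc_j\,\psi(s+jt)\Big).
\]
The second expression, which follows from \eqref{defX}, shows that
\[
|\Phi|_\alpha\le Ck,\qquad\Big|\int_\T\Phi\,ds\Big|\le C|\hat\psi(k)| .
\]
In the integral against $\rho$, the factor $X$ cancels the density of $\omega$. Integrating by parts, we find
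\[
L\int_\T\Phi\,d\rho=\int_0^1\chi_k(h(x))\,dx=\int_0^1\chi_k(s)\,dH(s)=2\pi\mathrm{i}k\,\hat\psi(k).
\]
Hence Lemma \ref{equi} gives
\[
2\pi k\,|\hat\psi(k)|\le CL\,|\hat\psi(k)|+CLk\,\delta^\kappa .
\]
By \eqref{Ldelta}, the first term on the right is absorbed by the left side when $k$ is large. We conclude that
\[
|\hat\psi(k)|\le Ck^{1/2-\alpha\kappa K/(8B)} .
\]
The numbers $\alpha$, $\kappa$ and $B$ do not depend on $K$, which is arbitrary. So $H$ is $C^\infty$.

Finally, $DH(s+\theta_i)=Df_i(H(s))\,DH(s)$. The zero set of $DH$ in $\T$ is thus closed and invariant under an irrational rotation. It is not all of $\T$, so it is empty. Therefore $h=H^{-1}$ belongs to ${\rm Diff}^\infty_+(\T)$, and Theorem \ref{main} is proved. \qed

\end{document}
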